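\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Area-minimizing planes and non-negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian $3$-manifold with non-negative scalar curvature is flat if it contains an area-minimizing surface with Euclidean area growth. Nothing is assumed about the topology of the manifold or its geometry at infinity. This removes asymptotic flatness from the theorem of O.~Chodosh and M.~Eichmair that settled a conjecture of R.~Schoen. The result has an effective form: unless the manifold is flat, a large disk of radius $\rho$ in a totally geodesic flat plane has a homologous competitor whose area is smaller by at least $c \log \rho$. Both the growth hypothesis and the logarithmic rate are optimal. We also show that, in asymptotically flat $3$-manifolds with non-negative scalar curvature, unbounded complete stable minimal immersions are automatically proper embeddings.
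\end{abstract}

\maketitle

\section{Introduction}

A stable minimal surface in a Riemannian $3$-manifold $(M,g)$ with non-negative scalar curvature cannot open up faster than the Euclidean plane. The proof of the positive mass theorem by R.~Schoen and S.-T.~Yau \cite{SY} turns on the borderline case. In this paper, we show that an area-minimizing surface that is borderline in this sense forces all of $(M,g)$ to be flat. This was known when $(M,g)$ is asymptotically flat. We need no information about $(M,g)$ at infinity.

Our conventions are collected in Appendix \ref{sec:conventions}. All manifolds are connected and complete, and their boundary is empty or weakly mean-convex. Surfaces are two-sided, and \emph{area-minimizing} is meant in the weak, homological sense. We write $|S|$ for the area of $S$.

We first recall the underlying mechanism. By the Gauss equation, the stability inequality for a minimal surface $\Sigma$ with second fundamental form $A$ and Gauss curvature $K$ reads
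\begin{equation}\label{eq:stability}
\frac12\int_\Sigma (R+|A|^2) f^2 \le \int_\Sigma |\nabla f|^2 + K f^2 \qquad \text{for all } f \in C_c^\infty(\Sigma).
\end{equation}
If $R \geq 0$ and $\Sigma$ has Euclidean area growth, then the right hand side tends to zero along logarithmic cut-off functions, and $\Sigma$ is a totally geodesic flat plane. This says little about the rest of $M$. Indeed, A.~Carlotto and R.~Schoen \cite{CS} have found scalar-flat metrics of positive mass on $\R^3$ that are Euclidean on a half-space. R.~Schoen conjectured that such examples disappear when stability is strengthened to area minimization. O.~Chodosh and M.~Eichmair confirmed this in their paper with A.~Carlotto:

\begin{theorem}[{\cite[Theorem 1.6]{CCE}}]\label{thm:CCE}
If an asymptotically flat Riemannian $3$-manifold with non-negative scalar curvature contains a non-compact area-minimizing boundary, then it is isometric to $\R^3$.
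\end{theorem}

Their proof builds on work of M.~Anderson and L.~Rodr\'iguez \cite{AR} and of G.~Liu \cite{Liu} on Ricci curvature. It produces further area-minimizing surfaces near the given one, and asymptotic flatness ensures that these are again flat planes. In a general manifold they might be spheres or positively curved planes. O.~Chodosh, M.~Eichmair, and V.~Moraru \cite{CEM} have overcome this difficulty for \emph{cylinders}: a complete orientable $3$-manifold with non-negative scalar curvature that contains an absolutely area-minimizing cylinder is flat. The case of tori is due to M.~Cai and G.~Galloway \cite{CG}, and H.~Hong and G.~Wang \cite{HW} treat half-cylinders and strips. These arguments use the topology of the surface, which is of no help for a plane. The extensions of Theorem \ref{thm:CCE} that we know of retain asymptotic flatness. M.~Eichmair and T.~Koerber \cite{EK} prove it for limits of isoperimetric surfaces in dimensions $4$ to $7$, where they show that it fails for general area-minimizing hypersurfaces. S.~He, Y.~Shi, and H.~Yu \cite{HSY} obtain related results up to dimension $8$. They allow for additional arbitrary ends if these are shielded by a region of positive scalar curvature.

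Our main result is the following. Here, $B^\Sigma_r$ denotes the intrinsic ball of radius $r$ about a fixed point of $\Sigma$.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a complete Riemannian $3$-manifold with non-negative scalar curvature. Assume that $\Sigma\subset M$ is an area-minimizing surface with
\begin{equation}\label{eq:growth}
\liminf_{r\to\infty} \frac{|B^\Sigma_r|}{\pi r^2}\ge 1 .
\end{equation}
Then $(M,g)$ is flat.
\end{theorem}

In particular, the plane joins the torus and the cylinder in the list of flat surfaces that can minimize area only in flat manifolds. The constant in \eqref{eq:growth} cannot be lowered. To see this, round off the tip of a cone of angle $2\pi\theta<2\pi$ to obtain a surface $\Sigma$ with $K \geq 0$. The slices of $\Sigma\times\R$ are area-minimizing, and their area ratio tends to $\theta$.

We derive Theorem \ref{thm:main} from a quantitative statement. Let $\Sigma \subset M$ be a flat plane and let $D_\rho\subset\Sigma$ be the disk of radius $\rho$ about a fixed point. The \emph{area deficit}
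\[
\delta(\rho)=\pi\rho^2-\inf\{|S| : S \text{ is a competitor for } D_\rho\}
\]
is non-negative, and it vanishes identically if and only if $\Sigma$ is area-minimizing. Competitors have the same boundary as $D_\rho$ and are homologous to it.

\begin{theorem}\label{thm:effective}
Let $(M,g)$ be a complete Riemannian $3$-manifold with non-negative scalar curvature that is not flat. Let $\Sigma\subset M$ be a properly embedded totally geodesic flat plane. Then
\[
\liminf_{\rho\to\infty}\frac{\delta(\rho)}{\log\rho}>0 .
\]
\end{theorem}

This is new even for asymptotically flat manifolds, where Theorem \ref{thm:CCE} only gives that $\delta$ is somewhere positive. The rate is optimal. In Appendix \ref{sec:example}, we write down a non-flat, asymptotically flat example with $\delta(\rho)=O(\log\rho)$.

Theorem \ref{thm:main} shows that R.~Schoen's conjecture requires neither a rate of decay, nor control of derivatives of the metric, nor any condition on other ends. We call an end $E\cong\{x\in\R^3:|x|\ge1\}$ of $M$ \emph{$C^0$-asymptotically flat} if $g_{ij}\to\delta_{ij}$ as $|x|\to\infty$.

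\begin{corollary}\label{cor:C0}
Let $(M,g)$ be a complete Riemannian $3$-manifold with non-negative scalar curvature that has a $C^0$-asymptotically flat end $E$. If there is an area-minimizing boundary whose intersection with $E$ is unbounded, then $(M,g)$ is isometric to $\R^3$.
\end{corollary}

The other rigidity results of \cite{CCE} concern stable minimal surfaces. They assume that the surface is properly embedded (following A.~Carlotto \cite{Carlotto}), or properly immersed, or that it does not cross itself. Working with the intrinsic condition \eqref{eq:growth} makes these assumptions unnecessary.

\begin{theorem}\label{thm:immersions}
Let $(M,g)$ be an asymptotically flat Riemannian $3$-manifold with non-negative scalar curvature. Every unbounded complete stable minimal immersion into $(M,g)$ is a proper embedding of a totally geodesic flat plane along which the scalar curvature vanishes. If $(M,g)$ is asymptotic to Schwarzschild with mass $m>0$ and has horizon boundary, then every complete stable minimal immersion is an embedding of a component of the horizon.
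\end{theorem}

We now describe the proof of Theorem \ref{thm:effective}. Assume that the deficit is $o(\log\rho)$. We replace one side of $\Sigma$ by a Euclidean half-space. In this half-space, we place a circle of radius $\rho$ at a depth $d$ comparable to $\log \rho$, and we solve the Plateau problem for it above a catenoidal obstacle. The least area is $\pi\rho^2+\pi d^2/\log\rho+o(\log\rho)$, so it behaves like a strictly convex function at some depth. On the other hand, the solution is nearly horizontal along its boundary. Thus a vertical translation of the circle extends to a variation of almost unit normal speed, and the Gauss--Bonnet formula shows that the least area is essentially concave in $d$ unless the solution meets negative scalar curvature. By a small conformal change, we confine the negative scalar curvature to any ball we like. In the limit, we obtain a totally geodesic flat surface through this ball.

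Several ingredients come from earlier work. Varying the height of the boundary is a device of R.~Schoen and S.-T.~Yau from their proof of the positive mass theorem in higher dimensions; see \cite{Schoen}. The conformal change and the final linearization are adapted from \cite{AR, Liu, CCE}. To keep minimizers from escaping, we use M.~Gromov's $\mu$-bubbles \cite{Gromov} in the manner of J.~Zhu \cite{Zhu}.

\section{A Plateau problem with an obstacle}\label{sec:plateau}

In this section and the next, $(M,g)$ has non-negative scalar curvature, $\Sigma \subset M$ is a properly embedded totally geodesic flat plane with
\begin{equation}\label{eq:hyp}
\liminf_{\rho\to\infty}\delta(\rho)/\log\rho=0,
\end{equation}
and $N$ is a side of $\Sigma$. We fix an open ball $B$ whose closure is compact and lies in the interior of $N$.

Attach the Euclidean half-space $\{(y,z)\in\R^2\times\R: z\le0\}$ to $N$ along $\Sigma$ so that the disks $D_\rho$ are centered at $y=0$. We call the resulting manifold $\hat N$ and its $C^{1,1}$ metric $g$. We write $r=|y|$, and $e_r, e_3$ for the radial and vertical unit fields in the half-space.

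Let $g_\eta$ be the smooth approximations of $g$ from Lemma \ref{lem:smoothing} and let $v\le0$ be the compactly supported function from Lemma \ref{lem:factor}. For small $t, \eta>0$, set
\[
\tilde g=(1+tv)^4g_\eta .
\]
Since $(1+tv)^5\tilde R=(1+tv)R_{g_\eta}-8t\Delta_{g_\eta} v$, we have
\begin{equation}\label{eq:scal}
\tilde R\ge-2\eta \ \text{ outside of } B \qquad\text{and}\qquad \tilde R\ge -C_0t \ \text{ in } B .
\end{equation}
Here and below, $C_0$ denotes constants that depend on $B$ but on none of the parameters. Geometric quantities refer to $\tilde g$ unless we say otherwise.

Next, we define the obstacle. Fix a smooth function $\beta:(0,\infty)\to(0,2]$ with $\beta(r)=r^2$ near $0$ and with $\beta>1$ and $\beta'<0$ on $[1,\infty)$. For small $c>0$, define $\vartheta(r)\in[0,\pi/2)$ by $\sin\vartheta=c\beta/r$ and let
\[
L=\Big\{z\le-\int_0^r\tan\vartheta\Big\}.
\]
Then
\begin{equation}\label{eq:L}
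\{r\le1,\ z\le-1\}\subset L\subset\{z\le-c\log^+r\}.
\end{equation}
The Euclidean upward normal of $\partial L$ is $X=\sin\vartheta\, e_r+\cos\vartheta\, e_3$, and the Euclidean mean curvature is $c\beta'/r$. Thus the mean curvature of $\partial L$ with respect to $\tilde g$ has the sign of
\[
(1+tv)\,c\beta'/r+4t\,X(v).
\]
Note that $X(2+z-r^2)=\cos\vartheta-2c\beta\geq 1/2$. By \eqref{eq:v}, we have $X(v)\le0$ on $\partial L$, and $X(v)$ is bounded away from zero on $\partial L\cap\{r\le1\}$ uniformly in $c$. Given $t$, we may therefore fix $c \in (0,t)$ so that \emph{the mean curvature of $\partial L$ is negative everywhere}.

We now keep $t$ and $c$ fixed and set
\[
s=\log\rho, \qquad \eta=\rho^{-3}.
\]
Using \eqref{eq:hyp}, we let $\rho\to\infty$ along a sequence with $\delta(2\rho)=o(s)$. Constants $C$ and terms $o(\cdot)$ may depend on $t$ and $c$.

To confine minimizers, choose a smooth proper function $\lambda:\hat N\to[0,\infty)$ with $|\nabla\lambda|\le1$ that vanishes on the ball of radius $3\rho$ about the origin. The solution of $\psi'=\psi^2/2+\eta$ with $\psi(0)=0$ blows up at some $\ell>0$. Let $\ell'>\ell$ be a regular value of $\lambda$ and of its restriction to $\partial \hat N$. Extend the unit normal $\nabla\lambda/|\nabla\lambda|$ of $\{\lambda=\ell'\}$ to a vector field $Y$ with $|Y|\le1$ and compact support in $\{\lambda>\ell\}$. Cutting off the equation for $\psi$ at a large height and setting $h=\psi\circ\lambda$, we obtain a smooth function $h\ge0$ with
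\begin{equation}\label{eq:h}
h=0 \ \text{ on } \{\lambda=0\},\qquad |\nabla h|\le h^2/2+\eta,\qquad h>|\dv Y| \ \text{ on } \{\lambda>\ell\}.
\end{equation}

Let $d\in J=[cs/4,3cs/4]$. Let $\mathcal C_d$ be the class of bounded sets $\Omega\subset\hat N\setminus\{z<-d\}$ of finite perimeter that contain $L\cap\{z\ge-d\}$. We define
\[
S(\Omega)=\partial\Omega\,\triangle\,(D_\rho\times\{-d\}),\qquad
\F_d(\Omega)=|S(\Omega)|+\int_\Omega h,\qquad
\Phi(d)=\inf_{\mathcal C_d}\F_d .
\]
Thus $S(\Omega)$ spans the circle $\Gamma=\partial D_\rho\times\{-d\}$. By \eqref{eq:L}, the set $L\cap\{z\ge-d\}$ lies in $\{r\le\rho^{3/4}\}$.

\begin{lemma}\label{lem:existence}
The function $\Phi$ is continuous and the infimum is attained. Let $\Omega$ be a minimizer and $S=S(\Omega)$. Then $S\setminus\Gamma$ is smooth and has mean curvature $-h$ with respect to the normal $\nu$ pointing out of $\Omega$. It is disjoint from $L$ and from $\{z=-d\}$. Any component of it that meets $\partial\hat N$ is a closed component of $\partial\hat N$.
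\end{lemma}

\begin{proof}
For $d<d'$, we have $\Phi(d)\le\Phi(d')\le\Phi(d)+2\pi\rho(d'-d)$. The first inequality follows by cutting at $\{z=-d\}$ and projecting vertically, and the second by attaching $D_\rho\times[-d',-d]$.

By the divergence theorem, removing $G=\Omega\cap\{\lambda>\ell'\}$ from $\Omega$ lowers $\F_d$ by at least $\int_G(h+\dv Y)\ge0$. We may thus minimize within a compact set, and a minimizer exists by compactness and lower semicontinuity.

For small $\tau>0$, the translates of $\partial L$ by at most $\tau e_3$ have negative mean curvature in $\{z \geq -d\}$. The divergence theorem, applied to the unit normal field of this foliation, shows that adding $(L+\tau e_3)\cap\{z\ge-d\}$ to $\Omega$ lowers $\F_d$ unless $\Omega$ already contains this set. Hence $S$ avoids $L$.

The remaining obstacles are $\partial\hat N$, which is weakly mean-convex, and the plane $\{z=-d\}$. Recall that $h\ge0$, and that $h=0$ near $D_\rho\times\{-d\}$. By the regularity theory for obstacle problems (cf.\ \cite[Theorem 1.3]{HI}) and the strong maximum principle, $S\setminus\Gamma$ is smooth with mean curvature $-h$, and its contact set is open and closed in the obstacles minus $\Gamma$. The contact set does not contain the disk inside of $\Gamma$, since $S$ avoids $L$. It does not contain the exterior of $\Gamma$, since $S$ is bounded.
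\end{proof}

The next lemma is the only place where the size of the deficit enters.

\begin{lemma}\label{lem:area}
Uniformly for $d\in J$, we have
\begin{equation}\label{eq:Phi}
\Phi(d)=\pi\rho^2+\frac{\pi d^2}{s}+o(s).
\end{equation}
If $\Omega$ is a minimizer and $S=S(\Omega)$, then $|S\cap B|\le C_0$. Moreover, with respect to the Euclidean metric and with $\nu_3=\langle\nu,e_3\rangle$,
\begin{equation}\label{eq:excess}
\int_{S\cap\{z\le0,\ r<2\rho\}}(1-\nu_3)\le Cs .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=d/s<c$. By \eqref{eq:L}, the set $\{-d\le z\le-b\log^+r\}$ belongs to $\mathcal C_d$. Since $v\le0$, we obtain
\begin{equation}\label{eq:upper}
\Phi(d)\le\pi\rho^2+\pi b^2s .
\end{equation}
Let $Z$ be a fixed smooth compact region that contains $B$ and the support of $v$. Comparing $\Omega$ with $\Omega\cup Z$ gives $|S\cap Z|\le C_0$. As $\eta\rho^2\to0$, it follows that
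\begin{equation}\label{eq:garea}
|S|_g\le\Phi(d)+C .
\end{equation}
For the rest of the proof, we compute with respect to $g$.

Let $W\subset\Sigma$ be the trace of $\Omega\cap N$, let $S^-=S\cap\{z\le0\}$, and let $S^+=S\setminus S^-$. Put $\sigma=1$ on $\{r<2\rho\}$ and $\sigma=-1$ on $\{r\ge2\rho\}$. The region $\Omega\cap N$ defines the competitor $S^+\cup(W\triangle D_{2\rho})$ for $D_{2\rho}$. Therefore,
\begin{equation}\label{eq:Splus}
|S^+|\ge\int_W\sigma-\delta(2\rho).
\end{equation}
For a vector field $V$ on the half-space that is independent of $z$, the divergence theorem gives
\begin{equation}\label{eq:div}
\int_{S^-}\langle V,\nu\rangle=\int_{\Omega\cap\{z<0\}}\dv V+\int_{D_\rho}V_3-\int_WV_3 .
\end{equation}
Here, $V_3$ may be any bounded function of $y$. Taking $V=\sigma e_3$ and using \eqref{eq:Splus}, we find
\[
\int_{S^-}(1-\sigma\nu_3)\le|S|-\pi\rho^2+\delta(2\rho).
\]
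Together with \eqref{eq:upper} and \eqref{eq:garea}, this proves \eqref{eq:excess}.

Now take the unit field $V=\mu\, e_r+\sigma\sqrt{1-\mu^2}\,e_3$, where $\mu=b\min\{r,1/r\}$. Its divergence is $2b$ on $\{r<1\}$ and zero elsewhere. By \eqref{eq:L}, the first term on the right of \eqref{eq:div} is at least $2\pi b(d-1)$. Moreover,
\[
\int_{D_\rho}V_3\ge\pi\rho^2-\pi b^2s-C,\qquad
\int_WV_3\le\int_W\sigma+\rho^{-2}|W\setminus D_{2\rho}|\le\int_W\sigma+C .
\]
In the last step, we used that the vertical projection of $S^-$ covers $W\setminus D_{2\rho}$. Adding \eqref{eq:Splus}, we arrive at
\[
|S|\ge\pi\rho^2+\pi b^2s-\delta(2\rho)-C .
\]
In view of \eqref{eq:upper} and \eqref{eq:garea}, this proves \eqref{eq:Phi}.
\end{proof}

We use \eqref{eq:Phi} to select the depth. Let
\[
\phi(d)=\frac{\pi d^2}{s}-\frac{\pi}{2s}\Big(d-\frac{cs}{2}\Big)^2,\qquad\text{so that}\qquad \phi''=\frac{\pi}{s}.
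\]
The function $\Phi-\phi-\pi\rho^2$ is $o(s)$ at the midpoint of $J$ and is $\pi c^2s/32+o(s)$ at the endpoints. For large $\rho$, it thus attains its minimum at an interior point of $J$. From now on, $d$ is such a point, $\Omega$ is a minimizer of $\F_d$, and $S=S(\Omega)$. Let $U$ be the set of points at distance at most $d/4$ from $\Gamma$.

\begin{lemma}\label{lem:boundary}
For large $\rho$, the surface $S$ is smooth with boundary $\Gamma$, and $\sup_{S\cap U}(1-\nu_3)=o(1)$.
\end{lemma}

\begin{proof}
Consider balls of radius $d/2$ centered at arbitrary points of $\Gamma$. There, the metric is Euclidean, $h=0$, and $S\setminus\Gamma$ is minimal. Move the center to the origin and rescale by $1/d$. The rescaled circles subconverge to a line, and the rescaled disks to a half-plane $\Pi_+\subset\{z=0\}$ with normal $e_3$. The areas of the rescaled surfaces are bounded, by minimality. By \eqref{eq:excess}, their integrals of $1-\nu_3$ are at most $Cs/d^2=o(1)$.

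A subsequence of the rescaled sets converges to a set $\Omega_\infty\subset\{z\ge0\}$. The surfaces converge to the current $\partial[\Omega_\infty]+[\Pi_+]$, whose normal must be $e_3$ almost everywhere. Consequently, $\Omega_\infty$ is either empty or the part of the ball in a slab $\{0<z<\tau\}$. In the second case, the current would have normal $-e_3$ on the half-plane opposite to $\Pi_+$. So the limit is $\Pi_+$ with multiplicity one. Since the integrals of $1-\nu_3$ tend to zero, the surfaces also converge as varifolds. The assertion follows from W.~Allard's interior and boundary regularity theorems \cite{Allard1, Allard2} and Schauder estimates.
\end{proof}

Let $S_0$ be the component of $S$ that contains $\Gamma$. For functions on $S_0$, we write
\[
Q(f_1,f_2)=\int_{S_0}\langle\nabla f_1,\nabla f_2\rangle-qf_1f_2,\qquad\text{where}\qquad q=|A|^2+\Ric(\nu,\nu)-\partial_\nu h .
\]

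\begin{prop}\label{prop:key}
For large $\rho$, the surface $S_0$ intersects $B$. Moreover,
\[
\int_{S_0}|\tilde R|+|A|^2\le C_0t\qquad\text{and}\qquad Q(1,\xi)^2\le C_0t\,Q(\xi,\xi)\quad\text{for all }\xi\in C^\infty_c(S_0\setminus U).
\]
\end{prop}

\begin{proof}
Let $w=1-\nu_3$ on $S_0\cap U$. Choose $0\le\zeta\le1$ with support in the interior of $U$, equal to $1$ near $\Gamma$, and with $|\nabla\zeta|\le C/d$. Set
\[
f_0=1-\zeta w\qquad\text{and}\qquad f=f_0+\xi .
\]
Since $f=\nu_3$ near $\Gamma$, there is a vector field supported near $S_0$ that equals $e_3$ near $\Gamma$ and has normal component $f$ along $S_0$. By Lemma \ref{lem:existence}, its flow for a short time $\tau$ of either sign deforms $S$ into $S(\Omega_\tau)$ for some $\Omega_\tau\in\mathcal C_{d-\tau}$. By the choice of $d$,
\[
F(\tau)=\F_{d-\tau}(\Omega_\tau)\ge\Phi(d-\tau)\ge\Phi(d)+\phi(d-\tau)-\phi(d),
\]
with equality at $\tau=0$. Hence $F''(0)\ge\pi/s$.

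The boundary term in $F'(\tau)$ does not depend on $\tau$, because a neighborhood of $\Gamma$ moves by translation. Differentiating the interior term gives $F''(0)=-\int_{S_0}f(\Delta f+qf)$. Let $n$ be the outward conormal of $S_0$ along $\Gamma$ and put
\[
I=Q(f_0,f_0)-\int_\Gamma\nu_3\,\partial_n\nu_3 .
\]
Integrating by parts, we conclude that
\begin{equation}\label{eq:lower}
I+2Q(1,\xi)+Q(\xi,\xi)\ge\frac{\pi}{s}.
\end{equation}

We now bound $I$ from above. By the Gauss equation and \eqref{eq:h},
\[
q=\tfrac12(\tilde R+|A|^2+h^2)-K-\partial_\nu h\ge\tfrac12(\tilde R+|A|^2)-K-\eta .
\]
On $U$, we have $q=|A|^2$, $1-f_0^2\le2w$, and $|\nabla w|^2\le2w|A|^2$. Let $\kappa$ be the geodesic curvature of $\Gamma$ in $S_0$. The Gauss--Bonnet formula gives
\begin{align*}
I\le{}&2\pi\chi(S_0)-\int_\Gamma(\kappa+\nu_3\,\partial_n\nu_3)-\frac12\int_{S_0}(\tilde R+|A|^2)+\eta|S_0|\\
&+\int_{S_0\cap U}\big(6w|A|^2+2w^2|\nabla\zeta|^2\big).
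\end{align*}
Along $\Gamma$, write $\nu=\sin\theta\,e_r+\cos\theta\,e_3$ and $n=\cos\theta\,e_r-\sin\theta\,e_3$, where $\theta=o(1)$ by Lemma \ref{lem:boundary}. Then $\kappa=\cos\theta/\rho$. Since $S_0$ is minimal there, $A(n,n)=-\sin\theta/\rho$, and so $\partial_n\nu_3=\sin^2\theta/\rho$. Thus
\[
\int_\Gamma(\kappa+\nu_3\,\partial_n\nu_3)=\frac1\rho\int_\Gamma\cos\theta\,(1+\sin^2\theta)\ge2\pi\ge2\pi\chi(S_0).
\]
By Lemma \ref{lem:boundary} and \eqref{eq:excess}, we have $6w\le1/4$ on $S_0 \cap U$ and $\int w^2|\nabla\zeta|^2=o(s/d^2)=o(1/s)$. Finally, $\eta|S_0|=O(1/\rho)$. Together with \eqref{eq:lower} for $\xi=0$, this yields
\begin{equation}\label{eq:main}
\frac{\pi}{s}\le I\le-\frac12\int_{S_0}\tilde R-\frac14\int_{S_0}|A|^2+o\Big(\frac1s\Big).
\end{equation}
If $S_0$ were disjoint from $B$, then the right hand side would be at most $o(1/s)$ by \eqref{eq:scal}. This is absurd for large $\rho$.

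By \eqref{eq:scal} and $|S\cap B|\le C_0$, the negative part of $\tilde R$ has integral at most $C_0t+o(1)$ over $S_0$. Thus \eqref{eq:main} gives the first estimate as well as $0<I\le C_0t$. The second estimate follows upon applying \eqref{eq:lower} to all multiples of $\xi$.
\end{proof}

\section{Totally geodesic sheets}\label{sec:sheets}

By a \emph{sheet}, we mean a complete connected two-sided surface $\Pi$, properly embedded in the interior of $N$, that is totally geodesic and along which $R=\Ric(\nu,\nu)=0$. Sheets are flat by the Gauss equation.

\begin{prop}\label{prop:sheets}
There is a sheet that intersects $\overline B$.
\end{prop}

\begin{proof}
Let $t_j\to0$. For each $j$, choose $\rho_j\ge j$ so large that Proposition \ref{prop:key} applies, and denote the corresponding objects by $\tilde g_j$, $h_j$, $L_j$, $\Omega_j$, $S_{0,j}$, $Q_j$. The metrics $\tilde g_j$ converge to $g$ in $C^1_{loc}(\hat N)$, and locally smoothly in the interior of $N$. On any compact set, $h_j=0$ for large $j$. The obstacles $L_j$ lie in $\{z\le0\}$ and converge to this half-space, while $d_j \to \infty$ if we choose $\rho_j$ large enough.

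By the compactness theorem for minimizers of perimeter, a subsequence of the $\Omega_j$ converges to a set $\Omega_\infty\supset\{z\le0\}$. This set minimizes perimeter with respect to compact perturbations among the subsets of $\hat N$ that contain $\{z\le0\}$. Since $\partial N$ is weakly mean-convex, we see as in Lemma \ref{lem:existence} that $\partial\Omega_\infty$ is a smooth properly embedded minimal surface. Each of its components is either a component of $\partial N$ or disjoint from $\partial N$. In the interior of $N$, the boundaries $\partial\Omega_j$ are area-minimizing, so they converge smoothly and with multiplicity one.

We may assume that points of $S_{0,j}\cap B$ converge to some $p\in\overline B$. Let $\Pi$ be the component of $\partial\Omega_\infty$ through $p$. It lies in the interior of $N$. Every compact connected region in $\Pi$ that contains $p$ is a smooth limit of graphs contained in $S_{0,j}$. By Proposition \ref{prop:key}, we have $A=0$ and $R=0$ along $\Pi$. Given $\xi\in C_c^\infty(\Pi)$, transplant it to functions $\xi_j$ on these graphs. Then $Q_j(\xi_j,\xi_j)$ is bounded, so that
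\[
-\int_\Pi\Ric(\nu,\nu)\,\xi=\lim_{j\to\infty}Q_j(1,\xi_j)=0 .
\]
Hence $\Ric(\nu,\nu)=0$ along $\Pi$.
\end{proof}

The following is a variant of the linearization argument in \cite{AR, Liu, CCE}. We do not need to know that different sheets are disjoint.

\begin{lemma}\label{lem:flat}
If the union of all sheets is dense in $N$, then $N$ is flat.
\end{lemma}

\begin{proof}
Along a sheet, $\Ric$ is trace-free, and $\Ric(\nu,\cdot)=0$ by the Codazzi equation. Wherever $\Ric\ne0$ on a sheet, the kernel of $\Ric$ is therefore exactly the normal line.

Suppose that $N$ is not flat. Then $\Ric\ne0$ at some point $p$ of a sheet $\Pi$. Choose points $p_j\to p$ with $p_j\notin\Pi$ that lie on sheets $\Pi_j$. By the preceding remark, $T_{p_j}\Pi_j\to T_p\Pi$. The exponential maps at $p_j$ and $p$ restrict to locally isometric coverings $\R^2\to\Pi_j$ and $\R^2\to\Pi$, and the former converge locally smoothly to the latter. On larger and larger disks in $\R^2$, we may thus write $\Pi_j$ as the normal graph over $\Pi$ of a function $f_j\not\equiv0$, where $f_j\to0$ locally smoothly.

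The condition that the graph be totally geodesic has the form $\nabla^2f_j=\Psi(x,f_j,\nabla f_j)$, with $\Psi$ smooth and $\Psi(x,0,0)=0$. By Gr\"onwall's inequality along rays, $m_j=|f_j(0)|+|\nabla f_j(0)|$ is positive and controls $f_j$ on compact sets. A subsequence of $f_j/m_j$ converges to a solution $f\not\equiv0$ of the linearized equation
\begin{equation}\label{eq:lin}
\nabla^2f+f\,\Rm(\nu,\cdot,\cdot,\nu)=0\qquad\text{on }\R^2 .
\end{equation}
Taking the trace, we see that $f$ is harmonic. If $f$ has no zeros, then it is constant by Liouville's theorem. Otherwise, the zero set of $f$ has an accumulation point. By \eqref{eq:lin}, the holomorphic function $f_{11}-if_{12}$ vanishes on this set, and hence everywhere. In both cases, $f$ is affine and non-zero on a dense set. It follows from \eqref{eq:lin} that $\Rm(\nu,\cdot,\cdot,\nu)=0$ along $\Pi$. Since $\Pi$ is flat and totally geodesic, we get $\Ric=0$ at $p$, a contradiction.
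\end{proof}

\section{Stable minimal immersions with Euclidean area growth}

The method in the next proof goes back to A.~V.~Pogorelov \cite{Pogorelov} and to T.~Colding and W.~Minicozzi \cite{CM}; closely related results are in \cite{ER, BC}. We include the argument for the form that we need.

\begin{lemma}\label{lem:growth}
Let $\varphi:\Sigma\to M$ be a complete stable minimal immersion with $R\circ\varphi\ge0$ whose induced metric satisfies \eqref{eq:growth}. Then $\Sigma$ is isometric to $\R^2$, the immersion is totally geodesic, and $R\circ\varphi=0$.
\end{lemma}

\begin{proof}
Stability and \eqref{eq:growth} pass to the universal cover, and no proper quotient of $\R^2$ satisfies \eqref{eq:growth}. We may thus assume that $\Sigma$ is simply connected. Let $r$ be the distance from the base point and let $\A(r)=|B^\Sigma_r|$. By the inequality of F.~Fiala and P.~Hartman (see \cite{Hartman, BC}),
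\[
\A''(r)\le2\pi-\int_{B^\Sigma_r}K
\]
in the sense of distributions. Let $Q_0$ be the quadratic form on the right of \eqref{eq:stability}. For a non-increasing function $f=f(r)$ with compact support and $f(0)=1$, it follows that
\begin{equation}\label{eq:radial}
0\le Q_0(f,f)\le2\pi+\int_0^\infty\A'\,(f')^2+\int_0^\infty\A''\,(f^2)' .
\end{equation}
The choice $f=(1-r/\rho)^+$ gives $\A(\rho)\le2\pi\rho^2$ for all $\rho > 0$.

Fix a smooth non-increasing function $\psi$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Let $f_T=\psi(T^{-1}\log r)$. Then
\[
(f_T^2)'''=\frac{2}{Tr^3}\,(\psi^2)'(T^{-1}\log r)+O(T^{-2}r^{-3}),\qquad \big((f_T')^2\big)'=O(T^{-2}r^{-3}),
\]
and both functions are supported in $[e^T,e^{2T}]$. We integrate by parts in \eqref{eq:radial} and use \eqref{eq:growth} along with $\A\le2\pi r^2$. As $T\to\infty$, we obtain
\[
Q_0(f_T,f_T)\le2\pi+\int_0^\infty\frac{2\A}{Tr^3}\,(\psi^2)'(T^{-1}\log r)\,dr+O(T^{-1})\le o(1).
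\]
By \eqref{eq:stability}, $A=0$ and $R\circ\varphi=0$. For $\xi\in C_c^\infty(\Sigma)$, the Cauchy--Schwarz inequality for $Q_0$ gives $\int K\xi=\lim_{T\to\infty}Q_0(f_T,\xi)=0$. Thus $K=0$.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:effective}]
Assume that \eqref{eq:hyp} holds and let $N$ be a side of $\Sigma$. Proposition \ref{prop:sheets} applies to every small ball in the interior of $N$. Thus $N$ is flat by Lemma \ref{lem:flat}. Since the sides of $\Sigma$ cover $M$, it follows that $(M,g)$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The surface $\Sigma$ is complete and stable. By Lemma \ref{lem:growth}, it is a totally geodesic flat plane. Its deficit vanishes, so $(M,g)$ is flat by Theorem \ref{thm:effective}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C0}]
Every component $\Sigma$ of an area-minimizing boundary satisfies
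\begin{equation}\label{eq:mod2}
|W|\le|W\,\triangle\,\partial G|
\end{equation}
for all compact $W\subset\Sigma$ and all bounded $G\subset M$ of finite perimeter.

For large $r_0$, no closed component lies in $\{|x|>r_0\}$. Indeed, by \eqref{eq:mod2}, such a component would enclose $\{|x|=r_0\}$ and yet have area at most that of $\{|x|=1\}$. Only finitely many components meet $\{|x|=r_0\}$. Hence some component $\Sigma$ is unbounded in $E$.

Let $\varepsilon>0$. Increase $r_0$ so that $g$ is sufficiently close to the Euclidean metric on $E_0=\{|x|\ge r_0\}$ and so that $\Sigma$ is transverse to $\partial E_0$. Let $W\subset\Sigma\cap E_0$ be a compact region whose boundary has length $\ell$. By Wirtinger's inequality, the Euclidean cone over a closed curve from its centroid has area at most $1/4\pi$ times the square of the length of the curve. Together with $W$, the cones over the components of $\partial W$ bound a set in $\R^3$ modulo $2$. Using its part in $E_0$ as $G$ in \eqref{eq:mod2}, we find
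\[
|W|\le(1+\varepsilon)\,\frac{\ell^2}{4\pi}+C_\varepsilon .
\]
The constant $C_\varepsilon$ is the area of $\partial E_0$. It can be omitted if the convex hull of $W$ lies in $E_0$. Applying this to intrinsic balls far out and integrating, we see that $\Sigma\cap E_0$ has infinite area. Hence $\A(r)=|B_r^\Sigma\cap E_0|$ tends to infinity. For almost every $r$, it satisfies $\A\le(1+\varepsilon)(\A'+C)^2/4\pi+C$, where $C$ is independent of $r$. Integration gives $\liminf\A(r)/\pi r^2\ge1/(1+\varepsilon)$. Thus \eqref{eq:growth} holds, and $(M,g)$ is flat by Theorem \ref{thm:main}.

Suppose that $\partial M\ne\emptyset$. Shortest geodesics from $\partial M$ to points of $E$ cross $\partial E$, so they start in a compact subset of $\partial M$. Since $M$ is flat and $\partial M$ is weakly mean-convex, the normal exponential map does not expand volume along these geodesics. Then $E$ has linear volume growth, which is false. So $M$ is a complete flat manifold without boundary that has cubic volume growth. It is therefore isometric to $\R^3$.
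\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:immersions}]
Let $\varphi:\Sigma\to M$ be an unbounded complete stable minimal immersion and let $u=|\varphi|$. By Lemmas E.2 and E.5 of \cite{CCE}, we have $u|A|\to0$ and $\langle\nu,\varphi/u\rangle\to0$ as $u\to\infty$. It follows that $|\nabla u|=1+o(1)$ and that the level curves of $u$ have geodesic curvature $(1+o(1))/u$ in $\Sigma$. In the chart at infinity, their curvature vectors are $-\varphi/u^2+o(1/u)$. By Fenchel's theorem, each level curve has length at least $(2\pi-o(1))u$, possibly infinite. The flow of $\nabla u/|\nabla u|^2$ maps level curves to level curves and stretches them at the rate $(1+o(1))/u$.

Fix $\varepsilon\in(0,1)$ and a point $x_1 \in \Sigma$ where $u$ is sufficiently large. For $\tau\ge u(x_1)$, let $\gamma_\tau\subset\{u=\tau\}$ be an arc of length $2\pi(1-\varepsilon)\tau$ that starts on the flow line through $x_1$. Flowing $\gamma_\tau$ back to the level of $x_1$ produces an arc of length at most $C\tau^\varepsilon$. Hence $\gamma_\tau$ lies within distance $(1+\varepsilon)\tau+C\tau^\varepsilon$ of $x_1$. By the co-area formula,
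\[
\liminf_{r\to\infty}\frac{|B^\Sigma_r|}{\pi r^2}\ge\frac{1-\varepsilon}{(1+\varepsilon)^3}.
\]
The left hand side does not depend on the base point, so \eqref{eq:growth} holds. By Lemma \ref{lem:growth}, $\Sigma$ is isometric to $\R^2$, the immersion is totally geodesic, and $R\circ\varphi=0$.

A component of a high level set of $u$ is a properly embedded plane curve whose curvature is bounded below by a positive constant. It is therefore closed and convex, and the flow sweeps out its exterior. This shows that $\varphi$ is proper and that $\{u=\tau\}$ is a single curve for large $\tau$. Its total curvature is $2\pi$, so its length is $(2\pi+o(1))\tau$. After rescaling, its image is thus $C^1$-close to a great circle traversed once, and is embedded. Hence $\varphi$ is injective outside of a compact set.

Suppose now that $\varphi(x)=\varphi(x')$. The two tangent planes share a line, so there are unit vectors $e,e'$ with $\varphi(x+\tau e)=\varphi(x'+\tau e')$ for all $\tau$. Then $x+\tau e=x'+\tau e'$ for all large $\tau$, and $x=x'$. This proves the first assertion.

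If $(M,g)$ is asymptotic to Schwarzschild with $m>0$, then there is no non-compact properly embedded stable minimal surface; see \cite{Carlotto} and \cite[Theorem 1.2]{CCE}. Thus every complete stable minimal immersion is bounded. By Lemma D.2 and Proposition 3.1 of \cite{CCE}, such an immersion is an embedding of a component of the horizon.
\end{proof}

\appendix

\section{Conventions}\label{sec:conventions}

The mean curvature of a surface is the tangential divergence of its unit normal $\nu$. The boundary of $M$ is \emph{weakly mean-convex} if its mean curvature with respect to the outward normal is non-negative. For a set $\Omega$ of finite perimeter, $\partial\Omega$ is the reduced boundary taken in an extension of the manifold across its boundary. In particular, it includes the part of $\partial M$ that $\Omega$ touches. We write $\triangle$ for the symmetric difference.

Let $\Sigma\subset M$ be a connected, two-sided, properly embedded surface without boundary that is either disjoint from $\partial M$ or a component of $\partial M$. Cutting $M$ along $\Sigma$ gives a manifold with two copies of $\Sigma$ in its boundary, or one copy if $\Sigma\subset\partial M$. A \emph{side} of $\Sigma$ is a choice of one copy together with the component $N$ that contains it. A \emph{competitor} for a compact region $W\subset\Sigma$ is a set $\partial\Omega\,\triangle\,W$, where $\Omega$ is a bounded set of finite perimeter in a side of $\Sigma$.

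We call $\Sigma$ \emph{area-minimizing} if no compact region of $\Sigma$ has a competitor of smaller area. Such surfaces are minimal and stable. They include the absolutely and the homologically area-minimizing surfaces of \cite{CEM}. They also include the components of \emph{area-minimizing boundaries}, by which we mean, as in \cite{CCE}, boundaries of regions that minimize perimeter under compact perturbations within $M$.

In Theorem \ref{thm:immersions}, the terminology is that of \cite[Appendix A]{CCE}. \emph{Asymptotically flat} means that the complement of a compact set is an end in which $b_{ij}=g_{ij}-\delta_{ij}$ satisfies $|b|+|x||\partial b|+|x|^2|\partial^2b|=o(1)$. \emph{Asymptotic to Schwarzschild} means that the same expression is $o(|x|^{-1})$ for $b_{ij}=g_{ij}-(1+m/2|x|)^4\delta_{ij}$. \emph{Horizon boundary} means that the closed minimal surfaces in $M$ are exactly the components of $\partial M$. Stable immersions are two-sided, and complete immersions have connected domain.

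\section{Two deformations of the metric}\label{sec:deformations}

We use the notation of Section \ref{sec:plateau}. The smooth structure of $\hat N$ near $\Sigma$ is given by Fermi coordinates $(y,z)$.

\begin{lemma}\label{lem:smoothing}
For every $\eta>0$, there is a smooth metric $g_\eta$ on $\hat N$ with $R_{g_\eta}\ge-\eta$ that is $\eta$-close to $g$ in $C^1$. It agrees with $g$ on $\{z\le0\}$, near $\partial\hat N$, and at distance greater than $\eta$ from $\Sigma$.
\end{lemma}

\begin{proof}
Near $\Sigma$ in $N$, we have $g=dz^2+\gamma_z$, where $\gamma_0$ is Euclidean and $\gamma_z-\gamma_0=O(z^2)$. Let $\{\phi_i\}$ be a locally finite partition of unity on $\Sigma$ with compact supports. Given $\varepsilon_i>0$, choose a logarithmic cut-off function $\chi_i:\R\to[0,1]$ that vanishes near $(-\infty,0]$, equals $1$ on $[\varepsilon_i,\infty)$, and satisfies $|z\chi_i'|+|z^2\chi_i''|\le\varepsilon_i$. Set
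\[
\chi=\sum_i\phi_i(y)\chi_i(z),\qquad g_\eta=dz^2+\gamma_0+\chi\,(\gamma_z-\gamma_0).
\]
Consider the thin region in $N$ where $\chi\ne1$. There, all first and second derivatives of $g$ and $g_\eta$ tend to zero with the $\varepsilon_i$, except for $\partial_z^2g$ and $\partial_z^2g_\eta$. So does $\partial_z^2g_\eta-\chi\,\partial_z^2g$. Hence $R_{g_\eta}-\chi R_g$ tends to zero. Over each compact subset of $\Sigma$, these errors are controlled by finitely many of the $\varepsilon_i$. It suffices to take each $\varepsilon_i$ sufficiently small.
\end{proof}

Condition \eqref{eq:hyp} and the conclusions of Section \ref{sec:sheets} are invariant under constant rescalings of $g$. The next construction is modeled on \cite{Liu} and \cite[Appendix J]{CCE}.

\begin{lemma}\label{lem:factor}
After rescaling $g$, there are $m>0$ and a smooth function $v\le0$ with compact support in the interior of $\hat N$ such that $\Delta_{g_\eta}v\le0$ outside of $B$ for all small $\eta$. On $\{z\le0\}$,
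\begin{equation}\label{eq:v}
v=-\exp\Big(-\frac{m}{2+z-r^2}\Big)\ \text{ where } 2+z-r^2>0,\qquad v=0\ \text{ elsewhere}.
\end{equation}
\end{lemma}

\begin{proof}
Continue the negative $z$-axis to an embedded arc that runs through the interior of $N$ and ends in $B$. After rescaling, a thin tube around this curve has coordinates $(y,\tau)\in\{|y|<3\}\times(-\infty,3)$ that agree with $(y,z)$ for $\tau\le0$ and in which $\{\tau\ge1\}\subset B$. Let $\psi=2+\tau-|y|^2$. Let $\zeta\ge0$ be smooth with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. Define $v=-\zeta(\tau)e^{-m/\psi}$ where $\psi>0$, and $v=0$ elsewhere. We have
\[
\Delta e^{-m/\psi}=m\psi^{-4}e^{-m/\psi}\big((m-2\psi)|\nabla\psi|^2+\psi^2\Delta\psi\big).
\]
On the compact set $\{\psi\ge0,\ \tau\le1\}$, $|\nabla\psi|$ is bounded away from zero and $\Delta\psi$ is bounded, uniformly in small $\eta$. The claim follows for large $m$.
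\end{proof}

\section{Sharpness of the logarithmic rate}\label{sec:example}

Metrics with decay $|x|^{-1}$ that are Euclidean outside of a cone have been constructed by Y.~Mao and Z.~Tao \cite{MT}, improving on \cite{CS}. Since we only need $R\ge0$, their idea of solving the linearized equation along rays gives an explicit example.

\begin{prop}
There is an asymptotically flat metric $g$ on $\R^3$ with $R\ge0$ and $R\not\equiv0$ that is Euclidean near $\{z\le0\}$ and in which the plane $\{z=0\}$ has deficit $\delta(\rho)\le\frac{\pi}{16}\log(1+\rho^2)$.
\end{prop}

\begin{proof}
Let $\bar g$ be the Euclidean metric, and write $x=(y,z)$, $r=|y|$, and $\varrho=|x|$. Let $\chi:\mathbb S^2\to[0,1]$ be smooth, not identically zero, and supported in $\{z>r\}$. Define $F$ by $F=0$ on $[0,1]$ and $F''=\varrho^{-2}e^{-1/(\varrho-1)}$ for $\varrho>1$. Then $F\le\varrho F'$ and $F'\le\varrho^2F''\le1$. Set
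\[
\psi=\chi(x/\varrho)\,F(\varrho)\,\varrho^{-2},\qquad k=\psi\,(2\,d\varrho^2-\bar g),\qquad g=\bar g+\varepsilon k .
\]
Note that $0\le\psi\le1/\varrho$ and $g\ge(1-\varepsilon\psi)\bar g$. Since $k-(\tr k)\bar g=2\psi\,d\varrho^2$, the linearized scalar curvature is
\[
\partial_i\partial_jk_{ij}-\Delta\tr k=2\varrho^{-2}\partial_\varrho^2(\varrho^2\psi)=2\chi F''\varrho^{-2}.
\]
Using that $|\nabla\chi|^2\le C\chi$, which holds for every smooth $\chi\ge0$ on $\mathbb S^2$, we estimate
\[
|k||\partial^2k|+|\partial k|^2\le C\chi\varrho^{-4}\big((F')^2+\varrho F''\big)\le C\chi F''\varrho^{-2}.
\]
Thus $R=(2\varepsilon+O(\varepsilon^2))\chi F''\varrho^{-2}$. For small $\varepsilon>0$, this is non-negative and not identically zero.

To bound the deficit, let $a=1+\varrho^2$ and $\mu=z(1+z^2)/(2a^2)$. On $\{z\ge0\}$, the vector field
\[
X=\frac{a-2z^2}{4a^2}\,y+\Big(1-\mu-\frac{1}{16(1+r^2)}\Big)e_3
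\]
has vanishing Euclidean divergence. We have $1/2\le X_3\le1$, and the squared length of the horizontal part of $X$ is at most $1/(16(1+r^2))$. Hence $|X|\le1-\mu$. On the support of $\psi$, we have $\mu\ge1/(23\varrho)$. Therefore $|X|\le1-\varepsilon\psi$ for small $\varepsilon$. By the divergence theorem, every competitor for $D_\rho$ in $\{z\ge0\}$ has $g$-area at least
\[
\int_{D_\rho}X_3=\pi\rho^2-\frac{\pi}{16}\log(1+\rho^2).
\]
Competitors in $\{z\le0\}$ have area at least $\pi\rho^2$.
\end{proof}

\end{document}
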